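\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dn}{\partial_{\mathbf{n}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

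\begin{document}

\title[Stability for the 3D Hall-MHD system]{Stability for the 3D incompressible Hall-MHD equations without magnetic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the constant magnetic fields near which the 3D incompressible Hall-MHD equations without magnetic diffusion are well-posed on the periodic domain. If the field is Diophantine and the fluid is viscous, sufficiently small and regular perturbations with zero mean generate unique global solutions, which decay at any prescribed algebraic rate. No symmetry is imposed. Without viscosity, small solutions exist on any prescribed finite time interval. If the field is not Diophantine, the Cauchy problem is ill-posed near it, even when an arbitrary finite loss of derivatives is allowed.
\end{abstract}
\maketitle

\section{Introduction and main results}

We study the Cauchy problem for the non-resistive Hall-magnetohydrodynamic (Hall-MHD) system
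\begin{equation}\label{hall}
\left\{\begin{aligned}
&\partial_t\uu+\uu\cdot\nabla\uu-\nu\Delta\uu+\nabla p=\BB\cdot\nabla\BB,\\
&\partial_t\BB+\uu\cdot\nabla\BB+\curl\big((\curl\BB)\times\BB\big)=\BB\cdot\nabla\uu,\\
&\dv\uu=\dv\BB=0,\\
&(\uu,\BB)|_{t=0}=(\uu_0,\BB_0)
\end{aligned}\right.
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$. The plasma has velocity $\uu$, magnetic field $\BB$, total pressure $p$ and viscosity $\nu\ge0$. The Hall term $\curl((\curl\BB)\times\BB)$ accounts for the motion of the electrons relative to the ions. It dominates resistivity in collisionless reconnection, in planetary magnetospheres and in neutron stars. Derivations and physical discussion can be found in \cite{ADFL}, \cite{JO2}, \cite{Li}.

The Hall term is quasilinear and of second order, so most of the mathematical theory uses magnetic diffusion to absorb it. With full diffusion, local solutions and small global solutions were constructed by Chae, Degond and Liu \cite{CDL}; see also \cite{CL}. Chae, Wan and Wu \cite{CWW} showed that the diffusion $(-\Delta)^\alpha\BB$ with $\alpha>1/2$ is enough for local solvability.

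When the Hall term is absent, a background magnetic field can take the place of one of the two dissipations. Chen, Zhang and Zhou \cite{CZZ} proved this on $\T^3$ for fields satisfying a Diophantine condition, and Zhai \cite{Zhai} treated the inviscid system on $\T^2$. Recent developments include \cite{JXY}, \cite{QSWX}. Zhai, Li and Zhao \cite{ZLZ} applied the method to the Hall-MHD system without viscosity, but they kept the full magnetic diffusion.

For the system \eqref{hall}, which has no magnetic diffusion, even local solvability is in question. Chae and Weng \cite{CW} showed that it is not globally well-posed on $\R^3$. Jeong and Oh \cite{JO1} proved that, for every $\nu\ge0$, it is ill-posed in all high Sobolev spaces near $\BB=0$ and near degenerate shear fields. The closest positive result is also theirs. In \cite{JO2} they obtained local solutions of the electron MHD equation (the equation for $\BB$ with $\uu=0$) for perturbations of a uniform field on $\R^3$, and announced an extension to \eqref{hall}. That proof rests on local smoothing and needs every bicharacteristic to escape to infinity, which cannot happen on a torus. To our knowledge, two problems have remained open for data without symmetry. Can \eqref{hall} be solved on $\T^3$ near some constant field, even for a short time? Is some constant field globally stable for \eqref{hall}?

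Building on the stabilization argument of \cite{CZZ}, \cite{Zhai}, we answer both questions affirmatively, and we identify all the constant fields $\nn\in\R^3$ that have these properties on $\T^3$ when $\nu>0$. They are exactly the Diophantine ones, that is, those for which there exist $c>0$ and $r>2$ with
\begin{equation}\label{dio}
|\nn\cdot\kk|\ge c|\kk|^{-r}\qquad\text{for all }\kk\in\Z^3\setminus\{0\}.
\end{equation}
Such vectors form a set of full measure.

Call a vector field on $\T^3$ \emph{admissible} if it is divergence free and has zero mean. A pair is admissible if both of its entries are. With $\BB=\nn+\bb$, the system becomes
\begin{equation}\label{pert}
\left\{\begin{aligned}
&\partial_t\uu+\uu\cdot\nabla\uu-\nu\Delta\uu+\nabla p=\nn\cdot\nabla\bb+\bb\cdot\nabla\bb,\\
&\partial_t\bb+\uu\cdot\nabla\bb+\nn\cdot\nabla\curl\bb+\curl\big((\curl\bb)\times\bb\big)=\nn\cdot\nabla\uu+\bb\cdot\nabla\uu,\\
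&\dv\uu=\dv\bb=0,\\
&(\uu,\bb)|_{t=0}=(\uu_0,\bb_0).
\end{aligned}\right.
\end{equation}

Our first theorem gives existence and stability.

\begin{theorem}\label{main}
Let $\nn$ satisfy \eqref{dio}. Suppose either that $\nu>0$ and $I=[0,\infty)$, or that $\nu=0$ and $I=[0,T]$ with $T<\infty$. For every integer $s\ge4$ and every $\gamma\ge2$ there exist an integer $N$ and constants $\varepsilon_0,C>0$ with the following property. If $(\uu_0,\bb_0)\in H^N(\T^3)$ is admissible and
\[
\varepsilon:=\|\uu_0\|_{H^N}+\|\bb_0\|_{H^N}\le\varepsilon_0,
\]
then \eqref{pert} has a unique solution $(\uu,\bb)\in C(I;H^s)$, and
\begin{equation}\label{decay}
\|\uu(t)\|_{H^s}+\|\bb(t)\|_{H^s}\le C\varepsilon(1+t)^{-\gamma},\qquad t\in I.
\end{equation}
On this set of data the solution map is Lipschitz from $L^2$ to $L^\infty(I;L^2)$. If the data are $C^\infty$, so is the solution, and for $\nu>0$ each of its Sobolev norms then decays faster than every power of $t$.
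\end{theorem}

Our second theorem shows that \eqref{dio} cannot be weakened.

\begin{theorem}\label{ill}
Let $\nu\ge0$, and suppose that $\nn\in\R^3$ satisfies \eqref{dio} for no choice of $c$ and $r$. For every integer $N$ and all $\varepsilon,T,\Lambda>0$ there is a smooth admissible $\bb_0$ with $\|\bb_0\|_{H^N}\le\varepsilon$ such that \eqref{pert}, with data $(0,\bb_0)$, has no solution in $C([0,T];H^4)$ satisfying
\[
\sup_{0\le t\le T}\big(\|\uu(t)\|_{H^4}+\|\bb(t)\|_{H^4}\big)\le\Lambda .
\]
\end{theorem}

\begin{remark}
From \cite{CZZ}, \cite{Zhai} we take the following idea. A cross term in the energy, combined with \eqref{dio}, gives integrable decay at the cost of derivatives, and this decay closes the high order estimate. In those papers the high order estimate is a standard commutator bound. For \eqref{hall} that bound loses a derivative. The new point is to use \eqref{dio} a second time, to straighten the field lines. In the straightened coordinates the second order part of the linearized Hall term becomes a skew-adjoint operator with constant coefficients; see \eqref{sym}.
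\end{remark}

\begin{remark}
Several tools come from elsewhere. The straightening lemma is the theorem of Arnold and Moser on vector fields on the torus \cite{Mo}, with time as an additional variable. We prove it by Herman's method \cite[Chapter 10]{Ma}; see also \cite{FGMP}. Coordinates adapted to the field lines are common in non-resistive MHD without the Hall term, e.g.\ \cite{AZ}. Systems with the structure of \eqref{sym} occur in the low Mach number limit \cite{MS}. Our iteration is modeled on \cite{SR}.
\end{remark}

\begin{remark}
The mechanism behind Theorem \ref{ill}, and the device of testing against a degenerating wave packet, are due to Jeong and Oh \cite{JO1}. What we add is an explicit packet for which all losses are polynomial in the frequency of the background. This allows us to reach every non-Diophantine $\nn$, including those with rationally independent components.
\end{remark}

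\begin{remark}
We do not compute $N$, and we do not claim that the solution stays in $H^N$. For $\nu=0$ the constant $\varepsilon_0$ depends on $T$, and global existence is not asserted.
\end{remark}

\section{The proof of Theorem \ref{main}}

We write $\dn=\nn\cdot\nabla$ and $\jb{t}=(1+t^2)^{1/2}$. The inner product of $L^2(\T^3)$ is $\langle\cdot,\cdot\rangle$, and $\mathbb P$ is the Leray projection. For vector fields, $[X,Y]=X\cdot\nabla Y-Y\cdot\nabla X$. This equals $\curl(Y\times X)$ when both fields are divergence free. For admissible pairs $U=(\uu,\bb)$ and $V=(v,\beta)$, set
\begin{align*}
\cA U&=\big(\nu\Delta\uu+\dn\bb,\ \dn\uu-\dn\curl\bb\big),\\
\cQ(U,V)&=\big(\mathbb P(\uu\cdot\nabla v-\bb\cdot\nabla\beta),\ [\uu-\curl\bb,\beta]\big).
\end{align*}
Both are admissible. System \eqref{pert} reads $\cF(U)=0$, where $\cF$ and its linearization are
\[
\cF(U)=\partial_tU-\cA U+\cQ(U,U),\qquad \cL_UV=\partial_tV-\cA V+\cQ(U,V)+\cQ(V,U).
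\]

It is essential that a time derivative count as a single derivative. Put $Z=(\partial_t,\nabla)$ and $\Omega_t=(t-1,t)\times\T^3$, and let $T=\infty$ when $\nu>0$. For functions defined for all real $t\le T$ and integers $m\ge0$, we use the norms
\[
|f|_{m,t}=\|f\|_{H^m(\Omega_t)},\qquad \|f\|_m=\sup_{t\le T}\jb{t}^2|f|_{m,t}.
\]
Let $\cX$ be the space of smooth admissible pairs for which all the norms $\|\cdot\|_m$ are finite. Let $\cX_0$ be the subspace of pairs that vanish for $t\le0$. Constants may depend on $\nn$, $\nu$ and $T$.

Three lemmas are needed at the outset. The first is the Poincar\'e inequality of \cite{CZZ}, \cite{Zhai}, which follows from \eqref{dio} and Plancherel's theorem.

\begin{lemma}\label{poin}
If $f$ has zero mean on $\T^3$, then $\|f\|_{H^\sigma}\le C\|\dn f\|_{H^{\sigma+r}}$ for all $\sigma\in\R$. Moreover, $\dn$ is invertible on smooth functions with zero mean.
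\end{lemma}

\begin{lemma}[\cite{Ho}, \cite{Mo}]\label{calc}
On a slab $\Omega_t$, for $|\alpha|\le m$,
\begin{align*}
\|fg\|_{H^m}&\le C_m\big(\|f\|_{L^\infty}\|g\|_{H^m}+\|f\|_{H^m}\|g\|_{L^\infty}\big),\\
\|[Z^\alpha,f]g\|_{L^2}&\le C_m\big(\|Zf\|_{L^\infty}\|g\|_{H^{m-1}}+\|f\|_{H^m}\|g\|_{L^\infty}\big).
\end{align*}
If $\|Z\eta\|_{L^\infty}\le1$, then also
\[
\|f(t,x+\eta(t,x))\|_{H^m}\le C_m\big(\|f\|_{H^{m+3}}+\|\eta\|_{H^{m+3}}\|f\|_{H^4}\big).
\]
\end{lemma}

The last inequality is the usual composition estimate in $C^m$, combined with $H^3(\Omega_t)\subset L^\infty$. The first one gives
\begin{equation}\label{Q}
|\cQ(U,V)|_{m,t}\le C_m\big(|U|_{m+2,t}|V|_{5,t}+|U|_{5,t}|V|_{m+2,t}\big).
\end{equation}

\begin{lemma}\label{kam}
There exist an integer $d_0\ge4$ and $\delta_0>0$ such that the following holds. If $(\uu,\bb)\in\cX$ and $\|\bb\|_{d_0}\le\delta_0$, then there is a smooth family of volume preserving diffeomorphisms $\Phi(t)=\mathrm{id}+\eta(t)$ of $\T^3$, with inverses $\Psi(t)=\mathrm{id}+\psi(t)$, such that
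\begin{equation}\label{conj}
\dn\Phi=(\nn+\bb)\circ\Phi,\qquad \|\eta\|_m+\|\psi\|_m\le C_m\|\bb\|_{m+d_0}\quad(m\ge0).
\end{equation}
\end{lemma}

\begin{proof}
We use Hamilton's inverse function theorem \cite[Theorem III.1.1.1]{Ha}. It states that a smooth tame map on an open subset of a tame Fr\'echet space, with values in such a space, has smooth tame local inverses, provided that its derivative is everywhere invertible and the family of inverses is smooth tame. We also use that nonlinear differential operators, composition, and inversion of diffeomorphisms are smooth tame on a compact manifold \cite[Section II.2]{Ha}.

Suppose first that $\bb$ is $2\pi$-periodic in $t$, so that $(t,x)\in\T^4$. For $\psi\in C^\infty(\T^4;\R^3)$ with $\|\nabla\psi\|_{L^\infty}<1/2$, put
\[
\Psi=\mathrm{id}+\psi,\qquad \Phi=\Psi^{-1}=\mathrm{id}+\eta,\qquad X=(\nabla\Psi)^{-1}\nn,\qquad \mathcal P(\psi)=X-\nn+\psi(t,0).
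\]
Gradients, inverses and compositions refer to $x$ only. Then $\mathcal P(0)=0$ and $\dn\Phi=X\circ\Phi$. The derivative of $\mathcal P$ is
\[
\mathcal P'(\psi)\chi=-(\nabla\Psi)^{-1}(X\cdot\nabla\chi)+\chi(t,0).
\]
Hence $\mathcal P'(\psi)\chi=f$ if and only if
\[
\dn(\chi\circ\Phi)=\big((\nabla\Psi)(a-f)\big)\circ\Phi,\qquad a(t)=\chi(t,0).
\]
The right side must have zero mean in $x$. This determines $a(t)$, because the mean of $(\nabla\Psi)\circ\Phi$ is within $1/2$ of the identity. Lemma \ref{poin} then determines $\chi$ up to a function of $t$, which is fixed by $\chi(t,0)=a(t)$. Since $\dn^{-1}$ commutes with $Z$ and loses $r$ derivatives, each of these operations is smooth tame. So $\mathcal P(\psi)=\bb$ is solvable near $0$, and $\Sigma:\bb\mapsto(\psi,\eta)$ is a smooth tame map with $\Sigma(0)=0$.

The derivative $\Sigma'(\bb)f$ is tame and linear in $f$. By homogeneity, there are $d_0$ and $\delta_0$ such that, in the Sobolev norms of $\T^4$,
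\[
\|\Sigma'(\bb)f\|_{H^m}\le C_m\big(\|f\|_{H^{m+d_0}}+\|\bb\|_{H^{m+d_0}}\|f\|_{H^{d_0}}\big)\qquad\text{if }\|\bb\|_{H^{d_0}}\le\delta_0 .
\]
Integration along the segment from $0$ to $\bb$ gives $\|\Sigma(\bb)\|_{H^m}\le C_m\|\bb\|_{H^{m+d_0}}$.

Now we use that $\bb$ is admissible. The field $X=\nn+\bb-\psi(t,0)$ is divergence free, so
\[
\dn\det\nabla\Phi=(\det\nabla\Phi)\,(\dv X)\circ\Phi=0.
\]
By Lemma \ref{poin} the determinant does not depend on $x$, and therefore it equals $1$. It follows that $X$ has the same mean as $X\circ\Phi=\nn+\dn\eta$, namely $\nn$. Thus $\psi(t,0)=0$ and $X=\nn+\bb$.

In the general case we extend $\bb|_{\Omega_t}$ to $\T^4$ by Seeley's reflection in $t$ \cite{Se} and a cutoff in $t$. This extension preserves admissibility and is bounded in every $H^m$, uniformly in the slab. After decreasing $\delta_0$, we obtain $\Phi$ on each slab. The curve $\sigma\mapsto\sigma\nn+\eta(t,\sigma\nn)$ is the integral curve of $\nn+\bb(t)$ through $0$, and the line $\R\nn$ is dense in $\T^3$. So $\eta(t)$ is determined by $\bb(t)$ alone. The maps constructed on different slabs therefore agree on overlaps, and \eqref{conj} follows.
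\end{proof}

\subsection{$L^2$ energy estimate}
Put $w=\uu-\curl\BB$. The equation $\cL_UV=F=(F_1,F_2)$ is the system
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\partial_tv+[\uu,v]-[\BB,\beta]+2v\cdot\nabla\uu-2\beta\cdot\nabla\BB-\nu\Delta v+\nabla p'=F_1,\qquad \dv v=0,\\
&\partial_t\beta+[w,\beta]+[\BB,\curl\beta-v]=F_2 .
\end{aligned}\right.
\end{equation}
The second order part of the Hall term is skew-adjoint, because
\begin{equation}\label{skew}
\big\langle[\BB,\curl\beta],\zeta\big\rangle=\big\langle(\curl\beta)\times\BB,\curl\zeta\big\rangle=-\big\langle\beta,[\BB,\curl\zeta]\big\rangle .
\end{equation}
Consider two solutions of \eqref{hall} that are continuous in $H^4$, with arbitrary means. Let $(\uu,\BB)$ be their average and $(v,\beta)$ their difference. Since the nonlinearity is quadratic, \eqref{lin} holds with $F=0$. By \eqref{skew},
\begin{align*}
\frac12\frac{d}{dt}\|(v,\beta)\|_{L^2}^2+\nu\|\nabla v\|_{L^2}^2
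=\langle\beta\cdot\nabla\BB-v\cdot\nabla\uu,v\rangle+\langle\beta\cdot\nabla w-v\cdot\nabla\BB,\beta\rangle .
\end{align*}
Consequently
\begin{equation}\label{L2}
\|(v,\beta)(t)\|_{L^2}\le\|(v,\beta)(0)\|_{L^2}\exp\Big(C\int_0^t\|\nabla(\uu,\BB)\|_{H^3}\,d\tau\Big).
\end{equation}
This proves uniqueness. Together with \eqref{decay}, it also proves the Lipschitz dependence on the data.

\subsection{High order energy estimate}
We next solve \eqref{lin} with bounds on all derivatives that are uniform in time.

\begin{lemma}\label{high}
Let $d_1=d_0+9$. There is $\delta\in(0,1)$ such that, for $U\in\cX$ with $\|U\|_{d_1}\le\delta$ and for $F\in\cX_0$, the equation $\cL_UV=F$ has a smooth admissible solution that vanishes for $t\le0$ and satisfies
\[
\sup_{t\le T}|V|_{m,t}\le C_m\big(\|F\|_{m+d_1}+\|U\|_{m+d_1}\|F\|_{d_1}\big)\qquad(m\ge0).
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Change of variables.} Take $\Phi$ from Lemma \ref{kam} and put
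\[
M=\nabla\Phi,\qquad g=M^{\top}M,\qquad W=M^{-1}\partial_t\Phi,\qquad X^*=M^{-1}(X\circ\Phi).
\]
Since $\det M=1$, the pullback $X\mapsto X^*$ obeys the rules
\begin{gather*}
\dv X^*=(\dv X)\circ\Phi,\qquad [X,Y]^*=[X^*,Y^*],\qquad(\curl X)^*=\curl(gX^*),\\
g(\nabla p')^*=\nabla(p'\circ\Phi),\qquad(\partial_tX)^*=\partial_tX^*-[W,X^*].
\end{gather*}
By \eqref{conj} we have $\BB^*=\nn$. We take as new unknowns
\[
z=v^*,\qquad h=g\beta^* .
\]
The reason for this choice is the identity
\[
[\BB,\curl\beta]^*=[\nn,\curl h]=\dn\curl h .
\]
Pull back \eqref{lin} and multiply the first equation by $g$. With $(g^{ij})=g^{-1}$ and $\tilde p=p'\circ\Phi$, this gives $\dv z=0$ and
\begin{align*}
&g\partial_tz+g[\uu^*-W,z]-g\dn(g^{-1}h)+2g(v\cdot\nabla\uu-\beta\cdot\nabla\bb)^*+\nabla\tilde p\\
&\hspace{6cm}=\nu\sum_{i,j}M^\top\partial_i\big(g^{ij}\partial_j(Mz)\big)+gF_1^*,\\
&\partial_t(g^{-1}h)+[w^*-W,g^{-1}h]+\dn\curl h-\dn z=F_2^* .
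\end{align*}
For $Y=(z,h)$ and $H=(gF_1^*,F_2^*)$, these equations take the form
\begin{equation}\label{sym}
G_0\partial_tY+\sum_{j=1}^3G_j\partial_jY+G_4Y+\mathcal KY+(\nabla\tilde p,0)=\nu(\Delta z+\mathcal Dz,0)+H .
\end{equation}
Here $G_4$ collects the terms of order zero, and
\begin{gather*}
G_0=\mathrm{diag}(g,g^{-1}),\qquad G_j=\mathrm{diag}\big((\uu^*-W)_j\,g,\ (w^*-W)_j\,g^{-1}\big)\quad(j=1,2,3),\\
\mathcal KY=(-\dn h,\ \dn\curl h-\dn z),\qquad
\mathcal Dz=\sum_{|\mu|,|\mu'|\le1}\partial_x^\mu\big(c_{\mu\mu'}\partial_x^{\mu'}z\big).
\end{gather*}
The matrices $G_0,\dots,G_3$ are symmetric. The operator $\mathcal K$ is skew-adjoint and has constant coefficients.

Let $\Gamma$ denote the list of matrices $G_0-\mathrm{Id},G_1,\dots,G_4,c_{\mu\mu'}$. Because $\det M=1$, their entries are polynomials without constant term in $Z^\alpha\eta$ and $(\partial_x^\alpha U)\circ\Phi$, $|\alpha|\le2$. For small $\delta$, Lemmas \ref{calc} and \ref{kam} give
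\begin{equation}\label{coef}
\|\Gamma\|_m\le C_m\|U\|_{m+d_0+5},\qquad
\|H\|_m\le C_m\big(\|F\|_{m+3}+\|U\|_{m+d_0+3}\|F\|_4\big).
\end{equation}
In particular $\|\Gamma\|_4\le C\delta$, and so $|\Gamma|+|Z\Gamma|\le C\delta\jb{t}^{-2}$ pointwise.

\emph{Step 2. The estimate.} Let $Y$ be a smooth solution of \eqref{sym} that vanishes for $t\le0$. For $m\ge4$ define
\[
e_m(t)=\sum_{|\alpha|\le m}\langle G_0Z^\alpha Y,Z^\alpha Y\rangle ,
\]
which is comparable to $\sum_{|\alpha|\le m}\|Z^\alpha Y(t)\|_{L^2}^2$. Since $\mathcal K$ commutes with $Z^\alpha$, the function $Z^\alpha Y$ solves \eqref{sym} with $H$ replaced by $R_\alpha+\nu(\sum_{|\mu|\le1}\partial_x^\mu R_{\alpha\mu},0)$, where
\begin{align*}
R_\alpha&=Z^\alpha(H-G_4Y)-[Z^\alpha,G_0]\partial_tY-\sum_{j=1}^3[Z^\alpha,G_j]\partial_jY,\\
R_{\alpha\mu}&=\sum_{|\mu'|\le1}[Z^\alpha,c_{\mu\mu'}]\partial_x^{\mu'}z .
\end{align*}
We pair this equation with $Z^\alpha Y$. The pressure drops out because $\dv Z^\alpha z=0$, and $\mathcal K$ drops out by skew-adjointness. Moreover,
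\[
|\langle\mathcal DZ^\alpha z,Z^\alpha z\rangle|\le C\delta\jb{t}^{-2}\|Z^\alpha z\|_{H^1}^2
\]
with $C$ independent of $\alpha$. If $\delta$ is small, independently of $m$, the viscous term therefore absorbs every occurrence of $\nabla Z^\alpha z$. We obtain
\begin{equation}\label{em}
\frac{d}{dt}e_m\le C_m\jb{t}^{-2}e_m+C_m\jb{t}^2\mathcal R,\qquad
\mathcal R=\sum_{|\alpha|\le m}\Big(\|R_\alpha\|_{L^2}^2+\sum_{|\mu|\le1}\|R_{\alpha\mu}\|_{L^2}^2\Big).
\end{equation}
By Lemma \ref{calc},
\[
\int_{t-1}^t\mathcal R\,d\tau\le C_m\jb{t}^{-4}\big(\|H\|_m^2+|Y|_{m,t}^2+\|\Gamma\|_m^2|Y|_{4,t}^2\big).
\]
Cover $[0,t]$ by the intervals $[t-i-1,t-i]$, $i=0,1,\dots$, and integrate \eqref{em}. Since $Y=0$ for $t\le0$, we find
\[
e_m(t)\le C_m\|H\|_m^2+C_m\int_0^t\jb{\tau}^{-2}\big(e_m(\tau)+\|\Gamma\|_m^2e_4(\tau)\big)\,d\tau .
\]
Gronwall's inequality, applied first with $m=4$ and then with general $m$, yields
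\begin{equation}\label{Y}
\sup_{t\le T}|Y|_{m,t}\le C_m\big(\|H\|_m+\|\Gamma\|_m\|H\|_4\big),\qquad m\ge4 .
\end{equation}

\emph{Step 3. Existence.} Let $\Pi_J$ be the orthogonal projection onto pairs $(z,h)$ of trigonometric polynomials of degree at most $J$ with $\dv z=0$. Projecting \eqref{sym} gives a linear ordinary differential equation on the range of $\Pi_J$, where $\Pi_JG_0\Pi_J$ is invertible. It has a smooth solution $Y_J$ that vanishes for $t\le0$. The projection commutes with $Z^\alpha$, and $Z^\alpha Y_J$ lies in its range. Hence Step 2 applies to $Y_J$, uniformly in $J$. A subsequence converges to a smooth solution $Y$ of \eqref{sym} satisfying \eqref{Y}.

The rules in Step 1 hold for arbitrary vector fields, so $V=(Mz,Mg^{-1}h)\circ\Psi$ solves \eqref{lin}. The divergence of the second equation is $(\partial_t+w\cdot\nabla)\dv\beta=0$, whence $\dv\beta=0$. Integrating \eqref{lin} over $\T^3$ shows that $V$ has zero mean. Finally, Lemmas \ref{calc} and \ref{kam} give
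\[
|V|_{m,t}\le C_m\big(|Y|_{m+4,t}+\|U\|_{m+d_0+4}|Y|_{4,t}\big).
\]
The stated bound follows from \eqref{coef} and \eqref{Y}.
\end{proof}

\subsection{A key lemma}
The magnetic field has no dissipation of its own. Its decay comes from the coupling through $\nn$, which we capture with a cross term as in \cite{CZZ}, \cite{Zhai}. The cross term is taken at negative order so that the viscosity also controls the contribution of the Hall term.

\begin{lemma}\label{key}
Let $\nu>0$. For $\sigma>0$, $m\ge0$, $t\ge0$ and admissible $V_0$,
\[
\|e^{t\cA}V_0\|_{H^m}\le C_\sigma\jb{t}^{-\sigma}\|V_0\|_{H^{m+2\sigma(r+1)}} .
\]
\end{lemma}

\begin{proof}
Let $(v,\beta)=e^{t\cA}V_0$ and $D=\sqrt{-\Delta}$. We have $\frac{d}{dt}\|(v,\beta)\|_{L^2}^2=-2\nu\|\nabla v\|_{L^2}^2$ and
\begin{align*}
\frac{d}{dt}\langle D^{-1}v,D^{-1}\dn\beta\rangle
&=\|D^{-1}\dn\beta\|_{L^2}^2-\|D^{-1}\dn v\|_{L^2}^2+\langle D^{-1}\dn\curl v-\nu Dv,D^{-1}\dn\beta\rangle\\
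&\ge\tfrac12\|D^{-1}\dn\beta\|_{L^2}^2-C\|\nabla v\|_{L^2}^2 .
\end{align*}
For a large constant $A$, the functional
\[
\mathcal E=A\|(v,\beta)\|_{L^2}^2-\langle D^{-1}v,D^{-1}\dn\beta\rangle
\]
is comparable to $\|(v,\beta)\|_{L^2}^2$. By Lemma \ref{poin}, it satisfies
\[
\frac{d}{dt}\mathcal E+c\|(v,\beta)\|_{H^{-r-1}}^2\le0 .
\]
We apply this to the part of the solution with frequencies $\pm\kk$. It shows that the $\kk$-th Fourier coefficient of $(v,\beta)(t)$ is bounded by
\[
C\exp\big(-ct|\kk|^{-2r-2}\big)|\widehat{V_0}(\kk)|\le C_\sigma\jb{t}^{-\sigma}|\kk|^{2\sigma(r+1)}|\widehat{V_0}(\kk)| .
\]
Summation over $\kk$ finishes the proof.
\end{proof}

Combining the last two lemmas, we invert $\cL_U$ with a fixed loss of derivatives and no loss of decay.

\begin{lemma}\label{inverse}
There is an integer $d\ge d_1$ such that, for $U\in\cX$ with $\|U\|_d\le\delta$ and for $F\in\cX_0$, the solution of Lemma \ref{high} belongs to $\cX_0$ and satisfies
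\begin{equation}\label{tame}
\|V\|_m\le C_m\big(\|F\|_{m+d}+\|U\|_{m+d}\|F\|_d\big)\qquad(m\ge0).
\end{equation}
\end{lemma}

\begin{proof}
For $\nu=0$ this is Lemma \ref{high}, since $T$ is finite. Let $\nu>0$, put $r'=\lceil4r+4\rceil$, and take $d=d_1+r'+5$. We have $\partial_tV-\cA V=F'$ with $F'=F-\cQ(U,V)-\cQ(V,U)$. In \eqref{Q} we place the time weight on $U$ and bound $V$ by Lemma \ref{high}. This gives
\[
\|F'\|_m\le C_m\big(\|F\|_{m+d_1+2}+\|U\|_{m+d_1+2}\|F\|_{d_1+5}\big).
\]
Both $V$ and $F'$ vanish for $t\le0$, so
\[
Z^\alpha V(t)=\int_0^\infty e^{\tau\cA}Z^\alpha F'(t-\tau)\,d\tau .
\]
By Lemma \ref{key} with $\sigma=2$ and Minkowski's inequality,
\[
|V|_{m,t}\le C_m\|F'\|_{m+r'}\int_0^\infty\jb{\tau}^{-2}\jb{t-\tau}^{-2}\,d\tau\le C_m\jb{t}^{-2}\|F'\|_{m+r'} .
\]
This proves \eqref{tame}.
\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}
Set
\[
\ell=d+2,\qquad L=\max\{14\ell,\ 2s+2+\ell\},\qquad N=3L.
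\]
Until the last step we assume that $U_0=(\uu_0,\bb_0)$ is smooth and that $0<\varepsilon\le1$.

\emph{Step 1. An approximate solution.} The Taylor coefficients of a solution at $t=0$ are given by
\[
U_{j+1}=\cA U_j-\sum_{i=0}^j\binom ji\cQ(U_i,U_{j-i}).
\]
They are admissible, and $\|U_j\|_{H^{N-2j}}\le C\varepsilon$ for $j\le L$. Choose $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and let
\[
U^{(0)}=\sum_{j\ge0}\chi(t/\tau_j)\frac{t^j}{j!}U_j .
\]
We take $\tau_j=1$ for $j\le L$. For $j>L$ we take $\tau_j\in(0,1]$ so small that the $j$-th term has $\|\cdot\|_{j-1}$ norm at most $2^{-j}\varepsilon$. Then $U^{(0)}\in\cX$ and $\|U^{(0)}\|_L\le C\varepsilon$. Moreover $U^{(0)}(0)=U_0$, and $\cF(U^{(0)})$ vanishes to infinite order at $t=0$.

\emph{Step 2. The iteration.} Fix $\varphi\in C_c^\infty((0,1)\times\R^3)$ with integral $1$ and with vanishing moments of orders $1,\dots,12\ell$. For $\theta\ge1$, let $S_\theta$ be convolution in $(t,x)$ with $\theta^4\varphi(\theta t,\theta x)$. The value $S_\theta f(t)$ depends only on $f|_{\Omega_t}$. Hence $S_\theta$ preserves $\cX_0$, and for $m,m'\ge0$,
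\begin{equation}\label{smooth}
\|S_\theta f\|_{m+m'}\le C_{m,m'}\theta^{m'}\|f\|_m,\qquad\|f-S_\theta f\|_\ell\le C\theta^{-12\ell}\|f\|_{13\ell}.
\end{equation}
With $\theta_j=2^{(3/2)^j}$, define
\[
E_j=\mathbf 1_{\{t\ge0\}}\cF(U^{(j)}),\qquad\cL_{U^{(j)}}V_j=-E_j,\qquad U^{(j+1)}=U^{(j)}+S_{\theta_j}V_j ,
\]
where $V_j\in\cX_0$ is given by Lemma \ref{inverse}. Since $U^{(j)}-U^{(0)}\in\cX_0$, we have $E_j\in\cX_0$. Since $\cF$ is quadratic,
\begin{equation}\label{err}
E_{j+1}=\cL_{U^{(j)}}(S_{\theta_j}V_j-V_j)+\cQ(S_{\theta_j}V_j,S_{\theta_j}V_j).
\end{equation}
We claim that, for a large constant $K$ and all sufficiently small $\varepsilon$,
\begin{equation}\label{ind}
\|U^{(i)}\|_\ell\le\delta,\qquad\|E_i\|_d\le K\varepsilon\,\theta_i^{-6\ell}\qquad\text{for all }i\ge0 .
\end{equation}
This is true for $i=0$. Suppose that it holds for all $i\le j$. In the proof of the induction step, constants do not depend on $i$, $j$ or $K$.

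For $i\le j$, \eqref{Q} gives $\|E_i\|_m\le C_m\|U^{(i)}\|_{m+2}$. Then \eqref{tame} and \eqref{smooth} give
\[
\|V_i\|_m\le C_m\|U^{(i)}\|_{m+\ell},\qquad\|U^{(i+1)}\|_{m+\ell}\le C_m\theta_i^\ell\|U^{(i)}\|_{m+\ell}.
\]
We have $\theta_0\cdots\theta_{i-1}\le\theta_i^2$, and the sequence $C_m^i\theta_i^{-\ell}$ is bounded. This proves the first of the two bounds
\begin{equation}\label{Vi}
\|V_i\|_m\le C_m\theta_i^{3\ell}\|U^{(0)}\|_{m+\ell}\quad(m\ge0),\qquad\|V_i\|_0\le CK\varepsilon\,\theta_i^{-6\ell}.
\end{equation}
The second is \eqref{tame} with $m=0$. From \eqref{err}, \eqref{Q}, \eqref{smooth} and $L\ge14\ell$ we now obtain
\[
\|E_{j+1}\|_d\le C\theta_j^{-12\ell}\|V_j\|_{13\ell}+C\theta_j^{2\ell}\|V_j\|_0^2\le C(1+K^2\varepsilon)\,\varepsilon\,\theta_j^{-9\ell},
\]
and $\theta_j^{-9\ell}=\theta_{j+1}^{-6\ell}$. Also
\[
\|U^{(j+1)}\|_\ell\le C\varepsilon+C\sum_{i\le j}\theta_i^\ell\|V_i\|_0\le CK\varepsilon .
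\]
Choosing $K$ large and then $\varepsilon_0$ small proves \eqref{ind}.

\emph{Step 3. Convergence.} Interpolation on each slab and \eqref{Vi} give, for every $m$,
\[
\|V_j\|_m\le C_m\|V_j\|_0^{1/2}\|V_j\|_{2m}^{1/2}\le C_m\theta_j^{-3\ell/2}\big(\varepsilon\|U^{(0)}\|_{2m+\ell}\big)^{1/2}.
\]
Thus $U^{(j)}$ converges in every norm to some $U\in\cX$ with $U(0)=U_0$. By \eqref{ind}, $\cF(U)=0$ for $t\ge0$. Since $L\ge2s+2+\ell$, we have $\|U\|_{s+1}\le C\varepsilon$. The Sobolev embedding in time yields
\begin{equation}\label{two}
\|U(t)\|_{H^s}\le C\varepsilon\jb{t}^{-2},\qquad t\in I .
\end{equation}
For $\nu=0$ this is \eqref{decay}, because $I$ is bounded.

\emph{Step 4. Faster decay.} Let $\nu>0$, and suppose that for some $m\ge2$ and $\sigma\ge2$,
\[
\|U(t)\|_{H^{m+2+4\sigma(r+1)}}\le a\jb{t}^{-\sigma}.
\]
Duhamel's formula and Lemma \ref{key} give
\[
\|U(t)\|_{H^m}\le Ca\jb{t}^{-2\sigma}+Ca^2\int_0^t\jb{t-\tau}^{-2\sigma}\jb{\tau}^{-2\sigma}\,d\tau\le C(a+a^2)\jb{t}^{-2\sigma}.
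\]
So the rate doubles at the cost of finitely many derivatives. We apply \eqref{two} with a sufficiently large integer in place of $s$, which enlarges $N$, and repeat this step finitely many times. This proves \eqref{decay}. The doubling requires no smallness, and every Sobolev norm of $U(t)$ is $O(\jb{t}^{-2})$ because $U\in\cX$. Hence every such norm decays faster than any power.

\emph{Step 5. Data in $H^N$.} Choose $N$ and $\varepsilon_0$ for the index $s+1$, and approximate $U_0\in H^N$ by its Fourier truncations. These are smooth and admissible, and their $H^N$ norms do not exceed that of $U_0$. The corresponding solutions satisfy \eqref{decay} in $H^{s+1}$. By \eqref{L2} they form a Cauchy sequence in $L^\infty(I;L^2)$, and by interpolation also in $L^\infty(I;H^s)$. The limit belongs to $C(I;H^s)$, solves \eqref{pert} and satisfies \eqref{decay}. Theorem \ref{main} is proved.\hfill$\square$

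\section{The proof of Theorem \ref{ill}}

We may assume that $N\ge4$ and $T\le1$. Put $P=N(N+6)+1$. Given $R_0\ge1$, condition \eqref{dio} fails with $r=P$ and $c=R_0^{-P}$ at some $\kk\in\Z^3\setminus\{0\}$. Taking $R=R_0|\kk|$, we obtain arbitrarily large $R$ for which there is $\kk\ne0$ with
\[
|\kk|\le R,\qquad|\nn\cdot\kk|\le\rho:=R^{-P}.
\]
In this section constants may depend on $\nn$, $N$ and $\Lambda$, but not on $R$ or $\kk$.

\subsection{A shear field close to $\nn$}
Among the vector products of $\kk$ with the standard basis vectors, two are linearly independent. Call them $\qq_1,\qq_2$, and let $Q=\lceil R^{N+3}\rceil$. The $(Q+1)^2$ numbers $\nn\cdot(i\qq_1+j\qq_2)$, $0\le i,j\le Q$, lie in an interval of length $2QR|\nn|$. By the pigeonhole principle, for large $R$ there is a nonzero integer vector $\qq_0\perp\kk$ with
\[
|\qq_0|\le2QR\le R^{N+5},\qquad|\nn\cdot\qq_0|\le2R|\nn|/Q\le\tfrac12R^{-N-1}.
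\]
Let $\qq$ be an integer multiple of $\qq_0$ whose length $\lambda$ lies in $[R^{N+5},2R^{N+5}]$. From now on, coordinates and components refer to the orthonormal frame
\[
\ee_1=\qq/\lambda,\qquad\ee_2=\kk/|\kk|,\qquad\ee_3=\ee_1\times\ee_2 .
\]
Then $|n_1|\le\frac12R^{-N-1}$ and $|n_2|\le\rho$. The map $x\mapsto(\qq\cdot x,\kk\cdot x)=(\lambda x_1,|\kk|x_2)$ is a surjective homomorphism from $\T^3$ to $\T^2$. Thus a function of $(x_1,x_2)$ with periods $2\pi/\lambda$ and $2\pi/|\kk|$ is a function on $\T^3$, and its mean over $\T^3$ equals its mean over a period rectangle.

Fix a smooth odd $2\pi$-periodic function $\phi$ with $\phi(\sigma)=\sigma$ on $[-1,1]$, and set
\[
f(x_2)=n_1+R^{-N-1}\phi(|\kk|x_2),\qquad\bar\BB=f\ee_1+n_3\ee_3,\qquad\bar J=\curl\bar\BB=-f'\ee_3 .
\]
Then $(0,\bar\BB)$ is a steady solution of \eqref{hall}, and $\|f-n_1\|_{C^N}\le C/R$. Put
\[
\kappa=R^{-N-1}|\kk|,\qquad y=x_2+n_1/\kappa .
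\]
We have $\kappa\le1$ and $\kappa\lambda\ge R^4$. If $0\le\lambda y\le1$, then $|\kk||x_2|\le1$, and so $f=\kappa y$.

\subsection{A concentrating wave packet}
For functions $\psi,h$ of $(t,x_1,x_2)$, the field $X=(\partial_2\psi,-\partial_1\psi,h)$ is divergence free, and $\curl X=(\partial_2h,-\partial_1h,-\Delta\psi)$. Therefore
\begin{equation}\label{red}
\partial_tX+[\bar\BB,\curl X]=\curl\big((\partial_t\psi+f\partial_1h)\ee_3\big)+(\partial_th-f\partial_1\Delta\psi)\ee_3 .
\end{equation}
Fix a nonzero real function $\chi\in C_c^\infty(-1,0)$, and let $\Theta(\sigma)=R^{-1}e^{iR\sigma}\chi(\sigma)$. Then $\|\Theta\|_{L^2}\le C/R$ and $c\le\|\Theta'\|_{L^2}\le C$. For $t\ge0$ and $y>0$ we choose
\[
\psi=e^{i\lambda x_1}y^{1/2}\Theta(\sigma),\qquad h=ie^{i\lambda x_1}y^{-1/2}\Theta'(\sigma),\qquad\sigma=\log(\lambda y)+\kappa\lambda t .
\]
These functions are compactly supported in $0<\lambda y<e^{-\kappa\lambda t}$. We extend them by zero to a full period in $x_2$, and then periodically. We have
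\[
\partial_y(y^{1/2}\Theta)=y^{-1/2}\big(\Theta'+\tfrac12\Theta\big),\qquad\partial_y^2(y^{1/2}\Theta)=y^{-3/2}\big(\Theta''-\tfrac14\Theta\big).
\]
Since $f=\kappa y$ on the support, it follows that
\begin{equation}\label{res}
\partial_t\psi+f\partial_1h=0,\qquad\partial_th-f\partial_1\Delta\psi=i\kappa\lambda e^{i\lambda x_1}y^{-1/2}\big(\tfrac14+\lambda^2y^2\big)\Theta .
\end{equation}
Let $\zeta=|\kk|^{-1/2}\operatorname{Re}X$. This field is smooth, admissible and independent of $x_3$. Using \eqref{red}, \eqref{res}, the bound $\lambda y\le1$ and $dy/y=d\sigma$, we find
\begin{equation}\label{z1}
c\le\|\zeta(t)\|_{L^2}\le C,\qquad\|f\partial_1\zeta\|_{L^2}\le C,\qquad\big\|\partial_t\zeta+[\bar\BB,\curl\zeta]\big\|_{L^2}\le\frac{C\kappa\lambda}{R}.
\end{equation}
At $t=0$ we have $e^{-1}\le\lambda y\le1$ on the support, so each derivative costs at most a factor $CR\lambda$. At time $t$ the support has measure at most $Ce^{-\kappa\lambda t}$. Hence
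\begin{equation}\label{z2}
\|\zeta(0)\|_{H^N}\le C(R\lambda)^N\le CR^{P-1},\qquad\|\zeta(t)\|_{L^1}\le Ce^{-\kappa\lambda t/2}.
\end{equation}

\subsection{Completing the proof of Theorem \ref{ill}}
Take
\[
\bb_0=(f-n_1)\ee_1+\rho\,\zeta(0).
\]
This field is smooth and admissible, and $\|\bb_0\|_{H^N}\le C/R\le\varepsilon$ for large $R$. Suppose that a solution with the bound in the theorem exists, and put $\beta=\nn+\bb-\bar\BB$. Then $\|(\uu,\beta)\|_{H^4}\le C$ on $[0,T]$, and $\beta(0)=n_2\ee_2+\rho\zeta(0)$. We compare the solution with $(0,\bar\BB)$ by means of \eqref{L2}. Since $|n_2|\le\rho$, this gives
\begin{equation}\label{small}
\|(\uu,\beta)(t)\|_{L^2}\le C\rho,\qquad0\le t\le T .
\end{equation}
The equation for $\beta$ is
\[
\partial_t\beta+[\bar\BB,\curl\beta]=[\bar J,\beta]+[\bar\BB,\uu]+[\beta,\uu-\curl\beta].
\]
We test it against $\zeta$, using \eqref{skew}, $\bar J\cdot\nabla\zeta=0$ and $\bar\BB\cdot\nabla\zeta=f\partial_1\zeta$. The result is
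\begin{align*}
\frac{d}{dt}\langle\beta,\zeta\rangle
={}&\big\langle\beta,\partial_t\zeta+[\bar\BB,\curl\zeta]\big\rangle-\langle\uu,f\partial_1\zeta\rangle\\
&-\langle\beta\cdot\nabla\bar J+\uu\cdot\nabla\bar\BB,\zeta\rangle+\big\langle[\beta,\uu-\curl\beta],\zeta\big\rangle .
\end{align*}
An integration by parts gives $\|\nabla\beta\|_{L^4}^2\le C\|\beta\|_{L^2}\|\nabla^2\beta\|_{L^\infty}$. Therefore
\[
\big\|[\beta,\uu-\curl\beta]\big\|_{L^2}\le C\|(\uu,\beta)\|_{L^2}\|(\uu,\beta)\|_{H^4}\le C\rho .
\]
Together with \eqref{z1} and \eqref{small}, this yields
\[
\Big|\frac{d}{dt}\langle\beta,\zeta\rangle\Big|\le C\rho\Big(\frac{\kappa\lambda}{R}+1\Big)\le\frac{C\rho\kappa\lambda}{R}.
\]
Since $\zeta$ has zero mean, $\langle\beta,\zeta\rangle(0)=\rho\|\zeta(0)\|_{L^2}^2\ge c\rho$. Let $t_*=4P(\log R)/(\kappa\lambda)$, which is less than $T$ for large $R$. By \eqref{z2},
\[
c\rho-C\rho\,\frac{\log R}{R}\le\langle\beta,\zeta\rangle(t_*)\le\|\beta(t_*)\|_{L^\infty}\|\zeta(t_*)\|_{L^1}\le CR^{-2P}=C\rho^2 .
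\]
This is impossible when $R$ is large. Theorem \ref{ill} is proved.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AZ} H. Abidi and P. Zhang, On the global solution of a 3-D MHD system with initial data near equilibrium, \emph{Comm. Pure Appl. Math.} 70 (2017), 1509--1561.

\bibitem{ADFL} M. Acheritogaray, P. Degond, A. Frouvelle and J.-G. Liu, Kinetic formulation and global existence for the Hall-magneto-hydrodynamics system, \emph{Kinet. Relat. Models} 4 (2011), 901--918.

\bibitem{CDL} D. Chae, P. Degond and J.-G. Liu, Well-posedness for Hall-magnetohydrodynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014), 555--565.

\bibitem{CL} D. Chae and J. Lee, On the blow-up criterion and small data global existence for the Hall-magnetohydrodynamics, \emph{J. Differential Equations} 256 (2014), 3835--3858.

\bibitem{CWW} D. Chae, R. Wan and J. Wu, Local well-posedness for the Hall-MHD equations with fractional magnetic diffusion, \emph{J. Math. Fluid Mech.} 17 (2015), 627--638.

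\bibitem{CW} D. Chae and S. Weng, Singularity formation for the incompressible Hall-MHD equations without resistivity, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016), 1009--1022.

\bibitem{CZZ} W. Chen, Z. Zhang and J. Zhou, Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain, \emph{Sci. China Math.} 65 (2022), 309--318.

\bibitem{FGMP} R. Feola, F. Giuliani, R. Montalto and M. Procesi, Reducibility of first order linear operators on tori via Moser's theorem, \emph{J. Funct. Anal.} 276 (2019), 932--970.

\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc. (N.S.)} 7 (1982), 65--222.

\bibitem{Ho} L. H\"ormander, The boundary problems of physical geodesy, \emph{Arch. Rational Mech. Anal.} 62 (1976), 1--52.

\bibitem{JO1} I.-J. Jeong and S.-J. Oh, On the Cauchy problem for the Hall and electron magnetohydrodynamic equations without resistivity I: illposedness near degenerate stationary solutions, \emph{Ann. PDE} 8 (2022); arXiv:1902.02025.

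\bibitem{JO2} I.-J. Jeong and S.-J. Oh, Wellposedness of the electron MHD without resistivity for large perturbations of the uniform magnetic field, arXiv:2402.06278.

\bibitem{JXY} Q. Jiu, Y. Xie and Z. Yan, Global regularity for non-resistive or non-viscous MHD system on the torus, arXiv:2602.04293.

\bibitem{Li} M. J. Lighthill, Studies on magneto-hydrodynamic waves and other anisotropic wave motions, \emph{Philos. Trans. Roy. Soc. London Ser. A} 252 (1960), 397--430.

\bibitem{Ma} S. Marmi, An introduction to small divisors, arXiv:math/0009232.

\bibitem{MS} G. M\'etivier and S. Schochet, The incompressible limit of the non-isentropic Euler equations, \emph{Arch. Ration. Mech. Anal.} 158 (2001), 61--90.

\bibitem{Mo} J. Moser, A rapidly convergent iteration method and non-linear partial differential equations I, II, \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1966), 265--315, 499--535.

\bibitem{QSWX} L. Qiao, J. Sun, J. Wu and F. Xu, Stabilization by a background magnetic field: global well-posedness of the full compressible viscous non-resistive MHD system without heat-conductivity, arXiv:2609.01488.

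\bibitem{SR} X. Saint Raymond, A simple Nash--Moser implicit function theorem, \emph{Enseign. Math.} 35 (1989), 217--226.

\bibitem{Se} R. T. Seeley, Extension of $C^\infty$ functions defined in a half space, \emph{Proc. Amer. Math. Soc.} 15 (1964), 625--626.

\bibitem{Zhai} X. Zhai, Stability for the 2D incompressible MHD equations with only magnetic diffusion, arXiv preprint, July 2023.

\bibitem{ZLZ} X. Zhai, Y. Li and Y. Zhao, Global small solutions to the inviscid Hall-MHD system, arXiv:2106.10501.

\end{thebibliography}

\end{document}
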